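\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Endpoint resolvent estimates and closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside a parabola, the resolvent of the Laplace--Beltrami operator on a compact manifold satisfies the Euclidean $L^p\to L^{p'}$ bound at the endpoint $p=2(n+1)/(n+3)$. We study the growth of the constant as the parabola closes up. In the absence of conjugate points we bound it in terms of the lengths and Poincar\'e maps of the closed geodesics. The bound has the correct order on surfaces and in nonpositive curvature. On an arbitrary compact surface, the spectral region can be enlarged if and only if there are no conjugate points and the multipliers of the closed geodesics stay away from the unit circle, and then it can be enlarged by a logarithm. The logarithmic region is also admissible for Anosov geodesic flows in every dimension.
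\end{abstract}

\maketitle

\section{Introduction and main results}

Kenig, Ruiz and Sogge \cite{KRS} showed that the resolvent $R(z)=(-\Delta-z)^{-1}$ in $\R^n$ obeys bounds between Lebesgue spaces which do not deteriorate near the spectrum. For the Stein--Tomas exponents
$$
p=\frac{2(n+1)}{n+3}\,,\qquad q=p'=\frac{2(n+1)}{n-1}\,,
$$
which are fixed from now on, their bound reads
\begin{equation}\label{eq:krs}
\|R(z)\|_{p\to q}\le C|z|^{-\frac1{n+1}}\,.
\end{equation}

Now let $M$ be a smooth, connected, compact Riemannian manifold without boundary of dimension $n\ge2$. Here one has to keep away from the eigenvalues. Dos Santos Ferreira, Kenig and Salo \cite{DKS} obtained the analogous bound for the Sobolev exponent $2n/(n+2)$ in the exterior $\im\sqrt z\ge\delta$ of a parabola. Frank and Schimmer \cite{FS} and, independently, Burq, Dos Santos Ferreira and Krupchyk \cite{BDK} reached the endpoint: for every $\delta>0$ there is a $C$ such that \eqref{eq:krs} holds for $\im\sqrt z\ge\delta$. It is also shown in \cite{FS} that on a Zoll manifold $\delta$ cannot be allowed to tend to zero as $|z|\to\infty$. We ask on which manifolds this can be allowed and, more precisely, how fast
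$$
\cN(\delta)=\limsup_{|z|\to\infty,\ \im\sqrt z\ge\delta}|z|^{\frac1{n+1}}\|R(z)\|_{p\to q}
$$
grows as $\delta\to0$.

Away from the endpoint, larger regions are known. For the Sobolev exponent and nonpositive curvature, Bourgain, Shao, Sogge and Yao \cite{BSSY} reached $\im\sqrt z\gtrsim1/\log|z|$; see \cite{BHSS,Cu} for other exponents and weaker hypotheses. At the endpoint the closest results concern the $L^2\to L^q$ norm of the spectral projection of $\sqrt{-\Delta}$ onto $[\lambda,\lambda+1/\log\lambda]$. Following work of Blair and Sogge \cite{BS}, Huang and Sogge \cite{HS} bounded it by $(\lambda/\log\lambda)^{1/q}$ in nonpositive curvature and by $\lambda^{1/q}(\log\lambda)^{-1/2}$ in negative curvature, and they showed that the first bound is sharp on flat manifolds. Zhang \cite{Zh} recently extended the two bounds to manifolds without conjugate points and to Anosov geodesic flows, respectively. Summing the second bound over spectral windows gives \eqref{eq:krs} in a logarithmic region up to a factor $\log\log|z|$.

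To state our results, let $\ell_\gamma$ be the length of a closed geodesic $\gamma$, not necessarily primitive. Let $h_\gamma$ be the sum of $\log|\rho|$ over the eigenvalues $\rho$ of its linearized Poincar\'e map with $|\rho|>1$, and set
$$
D(\delta)=1+\sup_\gamma\frac1{h_\gamma+\delta\ell_\gamma}\,.
$$
For the geodesic $\gamma=\gamma_\zeta$ with initial unit vector $\zeta$ we write $J_\gamma(s,t)=J_\zeta(s,t)=|\det Y_s(t)|$, where $Y_s$ is the normal Jacobi tensor with $Y_s(s)=0$ and $Y_s'(s)=I$. Thus $J_\zeta(0,r)$ is the volume density in polar coordinates.

\begin{theorem}\label{th:main}
Assume that $M$ has no conjugate points.
\begin{enumerate}[a)]
\item There are a constant $C$ and a nonincreasing function $\delta:[0,\infty)\to(0,\infty)$ with $\lim_{r\to\infty}\delta(r)=0$ such that
\begin{equation}\label{eq:main}
\|R(z)\|_{p\to q}\le C\,D(\im\sqrt z)^{\frac2{n+1}}\,|z|^{-\frac1{n+1}}\qquad\text{if}\quad \im\sqrt z\ge\delta(|z|)\,.
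\end{equation}
\item If $n=2$, one can take $\delta(r)=c/\log(2+r)$ with any $c>0$.
\item If, for some $\epsilon>0$,
\begin{equation}\label{eq:growth}
J_\zeta(0,r)\ge\epsilon\, r^{n+1+\epsilon}\qquad\text{for all $\zeta$ and all $r\ge1$}\,,
\end{equation}
then for any $c>0$ the bound \eqref{eq:krs} holds for $\im\sqrt z\ge c/\log(2+|z|)$.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:growth} holds for Anosov geodesic flows. It also holds for nonpositively curved manifolds with negative Ricci curvature, such as locally symmetric spaces of noncompact type of any rank; see Remark \ref{rem:growth}. To our knowledge, part c) is new even for hyperbolic manifolds.

The factor in \eqref{eq:main} is the correct one, and on surfaces the hypothesis on conjugate points cannot be dropped. Recall that manifolds of nonpositive curvature have no focal points, and that manifolds without focal points have no conjugate points.

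\begin{proposition}\label{th:opt}
For $0<\delta\le1$ the following holds, with constants depending only on $M$.
\begin{enumerate}[a)]
\item If $M$ is a surface without conjugate points, or a manifold of any dimension without focal points, then
$$
c\,D(\delta)^{\frac2{n+1}}\le\cN(\delta)\le C\,D(\delta)^{\frac2{n+1}}\,.
$$
\item If $M$ is a surface with conjugate points, then $\cN(\delta)\ge c\,\delta^{-1/3}$.
\end{enumerate}
\end{proposition}

Since $D$ is bounded precisely when $\inf_\gamma h_\gamma>0$, we obtain the following classification.

\begin{corollary}\label{cor}
Let $M$ be an arbitrary compact surface or a compact manifold without focal points. Then \eqref{eq:krs} holds in some region $\im\sqrt z\ge\delta(|z|)$ with $\delta(r)\to0$ if and only if $M$ has no conjugate points and $\inf_\gamma h_\gamma>0$. On a surface it then holds for $\im\sqrt z\ge1/\log(2+|z|)$.
\end{corollary}

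For instance, the parabolic region is optimal for every metric on a surface of nonnegative Euler characteristic, since such a metric has conjugate points or is flat \cite{Ho}. In nonpositive curvature, a single closed geodesic with $h_\gamma=0$ makes $\cN(\delta)$ grow as fast as on a flat torus.

Our classification is not complete for $n\ge3$. There we prove nothing about manifolds with conjugate points, and only the upper bound for manifolds with focal points but without conjugate points. We also do not know whether the logarithmic region is the largest possible one. By \cite[Lemma 10]{FS}, a region $\im\sqrt z\ge o(1/\log|z|)$ would improve B\'erard's sup-norm bound for eigenfunctions \cite{Be}.

We briefly describe the proof. As in \cite{BSSY}, we express the resolvent through the wave equation and use the Hadamard parametrix on the universal cover. As in \cite{BS,HS,Zh}, Lee's bilinear theorem \cite{Le} makes interactions between different directions negligible. We use it to attach one direction to each point of $M$. We then average over the position of a geodesic segment inside a long tube, in the spirit of Calder\'on's transference principle \cite{Ca}. This reduces the problem to a scalar inequality along a single geodesic. The idea of treating the Jacobi determinant in such an inequality by fractional integration appears in \cite{Zh}. The additional point here is that a loss arises only when the tube runs over itself, which forces the geodesic to be almost closed, and that the loss is limited by $1/h_\gamma$. The lower bounds use Gaussian beams, a classical tool; see, e.g., \cite{Ra}.

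\section{Hadamard parametrix for long times}\label{sec:par}

In this section and the next, $M$ has no conjugate points. After scaling the metric we may assume that its injectivity radius is at least $1$. We write $d=n-1$ and $P=\sqrt{-\Delta}$, and we note that
$$
\frac2q=\frac d{d+2}\,,\qquad 1-\frac2q=\frac2p-1=\frac2{n+1}\,.
$$
The unit tangent bundle $SM$ carries the Sasaki distance, and $\Phi_t$ is the geodesic flow. We work with parameters
\begin{equation}\label{eq:param}
T\ge1\,,\qquad 0<\theta\le\e^{-AT}\,,\qquad\lambda\ge\theta^{-A}\,,
\end{equation}
where $A$ is a large constant. All other constants in this section, including those in exponents, are independent of $T,\theta,\lambda$ and $A$. By choosing $A$ last we may therefore use, finitely many times, that $\e^{CT}$ is smaller than a given power of $1/\theta$ and that $\theta^{-C}$ is smaller than a given power of $\lambda$. A function is called \emph{tame} if its derivatives of order $k$ are bounded by $\theta^{-C_k}$ for each $k$.

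We call the pair $(T,\theta)$ \emph{closing} if the following holds. Whenever $\ell\in[1,4T]$ and $\dist(\Phi_\ell\zeta,\zeta)\le\theta^{1/2}$, there is a closed geodesic $\gamma$ with $\ell_\gamma\le3\ell$ such that either $h_\gamma\le1/T$ or
\begin{equation}\label{eq:closing}
J_\zeta(s,t)\ge\tfrac12J_\gamma(s,t)\qquad\text{for } s,t\in[0,4T]\,,\ t-s\ge\tfrac14\,.
\end{equation}
By compactness, for fixed $T$ this is true for all small $\theta$. In the appendix we show that for $n=2$ it is true for all $\theta\le\e^{-AT}$.

The goal of this section is to bound the operators
$$
W_\lambda[b]=\int_0^\infty b(t)\,\e^{\ii\lambda t}\cos(tP)\dd t\,.
$$

\begin{proposition}\label{prop:long}
Assume \eqref{eq:param} and let $b$ be supported in $[1/2,T]$ with $|b^{(k)}|\le C_k$ for all $k$. If $(T,\theta)$ is closing, then
$$
\|W_\lambda[b]\|_{p\to q}\lesssim D(1/T)^{\frac2{n+1}}\lambda^{2/q}\,.
$$
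If \eqref{eq:growth} holds, then $\|W_\lambda[b]\|_{p\to q}\lesssim\lambda^{2/q}$.
\end{proposition}

Two distinct points $x,y$ of the universal cover $\tilde M$ are joined by a unique geodesic, which is minimizing. Let $r=r(x,y)$ be its length, $\zeta=\zeta(x,y)$ its initial vector and $J=J_\zeta(0,r)$. The function $J$ is symmetric in $x$ and $y$. We use the following facts, for which we refer to \cite{Be,Bo} and \cite[Section 3 and Appendix B]{Ke}. The derivatives of order $k$ of $\Phi_t$ for $|t|\le20T$, and those of $r$, $\zeta$ and $J^{\pm1}$ on $\{1/4\le r\le20T\}$, are bounded by $\e^{C_kT}$. Moreover, for $1/2\le t\le T$ the kernel of $\cos(tP)$ on $\tilde M$ vanishes for $r>t$ and equals
$$
\sum_{j=0}^{j_0}w_j(x,y)\,\partial_t\chi_+^{j-d/2}(t^2-r^2)+O(\e^{CT})\,.
$$
Here $\chi_+^s(x)=x_+^s/\Gamma(s+1)$ and $w_0=c_n(r^d/J)^{1/2}$, and the derivatives of order $k$ of the $w_j$ are bounded by $\e^{C_kT}$.

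We call $a\in C^\infty(SM\times\R)$ \emph{admissible} if it is tame, bounded by $1$ and supported in $SM\times[1/2,T]$. We denote by $\Omega(a)$ the projection of its support to $SM$. Identifying functions on $M$ with their lifts, we set
$$
(G_ag)(x)=\lambda^{d/2}\int_{\tilde M}\e^{\ii\lambda r}a(\zeta,r)J^{-1/2}g(y)\dd y\,.
$$
The transpose of $G_a$ is $G_{\check a}$, where $\check a(\zeta,r)=a(-\Phi_r\zeta,r)$ is again admissible.

We integrate the parametrix against $b(t)\e^{\ii\lambda t}$ and use the asymptotic expansion of the Fourier integral at the singularity $t=r$. Its terms involve only derivatives of $b$ at $r$, and the leading one is a constant times $\lambda^{d/2}\e^{\ii\lambda r}b(r)J^{-1/2}$. At most $\e^{CT}$ deck transformations contribute to the kernel on $M$. Hence
\begin{equation}\label{eq:par}
W_\lambda[b]=C\,G_a+(\text{an operator with kernel }O(\e^{CT}))
\end{equation}
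with an admissible $a$. The second term is negligible in Proposition \ref{prop:long}. For the first one we need four lemmas.

\begin{lemma}\label{lem:bil}
There is a $\beta>0$, depending only on $n$, such that for admissible $a_1,a_2$ with $\dist(\Omega(a_1),\pm\Omega(a_2))\ge\theta^2$ for both signs,
$$
\|G_{a_1}g_1\cdot G_{a_2}g_2\|_{q/2}\le\theta^{-C}\lambda^{4/q-2\beta}\|g_1\|_p\|g_2\|_p\,.
$$
\end{lemma}

\begin{proof}
We use the following case of the theorems of Stein \cite{St} and Lee \cite[Theorem 1.1]{Le}. Let $q_0=2(n+2)/n$, $0<\kappa\le2^{-1/2}$ and $\psi_\kappa(\eta)=\kappa^{-2}(1-\sqrt{1-\kappa^2|\eta|^2})$. For $X=(X',X_n)\in\R^n$ and $\Lambda\ge1$ let
$$
(S_\pm u)(X)=\int_{\R^d}\e^{\ii\Lambda(X'\cdot\eta+X_n\psi_\kappa(\eta)+E_\pm(X,\eta))}b_\pm(X,\eta)u(\eta)\dd\eta\,,
$$
where $b_\pm$ is supported in $\{|X|\le1,\ |\eta\mp e_1|\le\epsilon_0\}$. There are $\epsilon_0$ and $k_0$, depending only on $n$, such that if $\|b_\pm\|_{C^{k_0}}\le1$ and $\|E_\pm\|_{C^{k_0}}\le\epsilon_0$ on $\{|X|\le2,\ |\eta|\le5/4\}$, then
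\begin{equation}\label{eq:lee}
\begin{split}
\|S_\pm u\|_q&\lesssim\Lambda^{-n/q}\|u\|_2\,,\\
\|S_+u_+\cdot S_-u_-\|_{q_0/2}&\lesssim\Lambda^{-\frac{2n}{q_0}+\frac1{2n+4}}\|u_+\|_2\|u_-\|_2\,.
\end{split}
\end{equation}
The curvature and transversality hypotheses of these theorems hold uniformly because $\psi_\kappa''$ is uniformly positive definite. Their constants depend on finitely many derivatives; compare the use of Lee's theorem in \cite[Appendix]{HS}. For $n=2$ the second bound is H\"ormander's $L^2$ theorem \cite{Hor} applied to $u_+\otimes u_-$.

Since we may lose powers of $\theta$, we can restrict $x$ to a ball of radius $\rho=\theta^{C_1}$ around a point $x_0$, with $C_1$ large, and use normal coordinates there. We write $y=\exp_{x_0}(s\omega)$ and restrict $\omega$ in each of the two factors to a cap of radius $\theta^3$. By Minkowski's inequality we may also freeze $s$ in each factor. The phase is
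$$
r(x,y)=s-x\cdot\omega+E(x,\omega)\,,
$$
where $E$ vanishes to second order at $x=0$ and has derivatives of order $k$ bounded by $\e^{C_kT}$.

The angle between the centers of the caps lies in $[\theta^2/2,\pi-\theta^2/2]$. Taking the complex conjugate of one factor replaces $\omega$ by $-\omega$, so we may assume that the angle is at most $\pi/2$. After a rotation the centers are $(\pm\kappa e_1,\sqrt{1-\kappa^2})$ with $\theta^2\lesssim\kappa\le2^{-1/2}$. We substitute
$$
\omega=\big(\kappa\eta,\sqrt{1-\kappa^2|\eta|^2}\big)\,,\qquad x=\rho\,(-\kappa^{-1}X',\kappa^{-2}X_n)\,.
$$
Up to unimodular factors independent of $\eta$, this produces operators $S_\pm$ with $\Lambda=\lambda\rho$, tame amplitudes and $\|E_\pm\|_{C^{k_0}}\le\e^{CT}\rho\kappa^{-4}\le\epsilon_0$. The first bound in \eqref{eq:lee}, which concerns only one cap, gives $\|G_a\|_{2\to q}\le\theta^{-C}\lambda^{1/q}$ for every admissible $a$. By transposition the same bound holds from $L^p$ to $L^2$.

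Consequently, the map $(g_1,g_2)\mapsto G_{a_1}g_1\cdot G_{a_2}g_2$ from $L^u\times L^u$ to $L^{v/2}$ has norm at most $\theta^{-C}\lambda^{d(1/u-1/v)}$ at $(1/u,1/v)=(1/p,1/2)$. The same bound holds at $(1,0)$, by the size of the kernels. At $(1/2,1/q_0)$ it holds with an additional factor $\lambda^{-1/(2n+4)}$, by the second bound in \eqref{eq:lee}. The point $(1/p,1/q)$ lies in the interior of the triangle spanned by these three points, and $d(1/p-1/q)=4/q$. Bilinear interpolation proves the lemma.
\end{proof}

\begin{lemma}\label{lem:dir}
Let $(a_i)$ be a family of at most $\theta^{-C}$ admissible amplitudes and let $\|g_i\|_p\le1$. There is a measurable unit vector field $w$ on $M$ such that, with
$$
E_i=\big\{x:\ \dist\big(\Omega(a_i),\{w(x),-w(x)\}\big)\le\theta^{3/2}\big\}\,,
$$
we have $\|G_{a_i}g_i\|_{L^q(M\setminus E_i)}\le\theta^{-C}\lambda^{2/q-\beta}$ for all $i$.
\end{lemma}

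\begin{proof}
By a tame partition of unity on $SM$ we split all $G_{a_i}g_i$ into a total of at most $\theta^{-C}$ functions $u_j$, whose amplitudes have sets $\Omega_j$ of diameter at most $\theta^2$. For $x\in M$ let $j(x)$ be the first index which maximizes $|u_j(x)|$. If the maximum is positive, we choose $w(x)\in\Omega_{j(x)}\cap S_xM$; otherwise the choice is irrelevant.

Suppose that $u_j$ is a piece of $G_{a_i}g_i$, that $x\notin E_i$ and that $u_j(x)\ne0$. Then $\dist(\Omega_j,\pm\Omega_{j(x)})\ge\theta^2$ and $|u_j(x)|^2\le|u_j(x)u_{j(x)}(x)|$. So outside $E_i$ we have $|u_j|^2\le\sum_k|u_ju_k|$, with the sum over those $k$ to which Lemma \ref{lem:bil} applies.
\end{proof}

The next bound contains no loss of powers of $\e^T$.

\begin{lemma}\label{lem:piece}
Let $\zeta_0\in SM$ and $1/3\le r_0\le2T$. If $a$ is admissible and supported where $\dist(\zeta,\zeta_0)\le\theta^{7/8}$ and $|r-r_0|\le\theta$, then
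$$
\|G_a\|_{p\to q}\lesssim(\lambda\theta)^{2/q}J_{\zeta_0}(0,r_0)^{-\frac1{n+1}}\,.
$$
\end{lemma}

\begin{proof}
Put $J_0=J_{\zeta_0}(0,r_0)$ and lift $\gamma_{\zeta_0}$ to $\tilde M$. Only points $x$ and $y$ within distance $\theta^{3/4}$ of $\gamma_{\zeta_0}(0)$ and $\gamma_{\zeta_0}(r_0)$, respectively, contribute. These two balls embed in $M$, and $J\approx J_0$ on their product. Thus $\|G_a\|_{1\to\infty}\lesssim\lambda^{d/2}J_0^{-1/2}$, and by interpolation it suffices to show that $\|G_a\|_{2\to2}\lesssim\theta$.

We use normal coordinates $x=(x',s)$ and $y=(y',t)$ in the two balls, with the last axes along the geodesic. Then $r=r_0+t-s+O(\e^{CT}\theta^{3/2})$, so $|t-s|\le2\theta$ on the support of the kernel. By Schur's test in $(s,t)$ it suffices to bound by a constant the operator $S$ on $L^2(\R^d)$ obtained by fixing $s$ and $t$. Its kernel is $\lambda^{d/2}\e^{\ii\lambda r}b(x',y')$ with a tame function $b=O(J_0^{-1/2})$. The kernel of $SS^*$ is
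$$
\lambda^d\int\e^{\ii\lambda(x'-\tilde x')\cdot\Xi}\,b(x',y')\overline{b(\tilde x',y')}\dd y'\,,
$$
where $\Xi$ is the mean value of $\nabla_{x'}r$ over the segment from $\tilde x'$ to $x'$.

At the centers of the balls, $\partial_{x'}\partial_{y'}r$ equals $-Y_0(r_0)^{-1}$ up to transposition. Throughout the balls it differs from this value by a factor $I+O(\theta^{1/2})$. Hence $y'\mapsto\Xi$ is a diffeomorphism with tame inverse and with Jacobian comparable to $1/J_0$. In the variable $\Xi$ the amplitude is therefore tame and bounded by a constant. After we rescale $x'$, $\tilde x'$ and $\Xi$ by $\lambda^{1/2}$, its derivatives up to any fixed order are bounded by a constant as well. The Calder\'on--Vaillancourt theorem \cite{CV} gives $\|SS^*\|\lesssim1$.
\end{proof}

The last lemma concerns a single geodesic $\gamma$. In a parallel orthonormal normal frame the Jacobi equation reads $Y''+K(t)Y=0$. The limit $V(t)=\lim_{s\to-\infty}Y_s'(t)Y_s(t)^{-1}$ exists, and it is symmetric, uniformly bounded and satisfies $V'+V^2+K=0$ \cite{Gr,Eb}. Let $U'=VU$ with $U(0)=I$, and let $\tau(t)=\int_0^t(U^\top U)^{-1}$. Then
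\begin{equation}\label{eq:Y}
Y_s(t)=U(t)\big(\tau(t)-\tau(s)\big)U(s)^\top\,,
\end{equation}
since both sides solve the same initial value problem.

Now let $\gamma$ be closed, of length $\ell$ and with holonomy $O$, so that $K(t+\ell)=O^\top K(t)O$. Then $V(t+\ell)=O^\top V(t)O$ and $U(t+\ell)=O^\top U(t)B$ with $B=OU(\ell)$. The linearized Poincar\'e map acts as $B$ on the graph of $V(0)$, which is an invariant Lagrangian subspace. Its eigenvalues are therefore those of $B$ and their inverses.

By \eqref{eq:Y} we have $Y_s'(0)Y_s(0)^{-1}=V(0)-\tau(s)^{-1}$, so $\tau(s)^{-1}\to0$ as $s\to-\infty$. An eigenvector $\xi$ of $B^\top$ with eigenvalue of modulus less than one would satisfy $\int_{-\infty}^0|(U^\top)^{-1}\xi|^2\dd t<\infty$, which contradicts this. We conclude that
\begin{equation}\label{eq:h}
h_\gamma=\log|\det B|=\int_0^\ell\tr V\dd t\,.
\end{equation}

For functions $F,H\ge0$ on $\R$ we put
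$$
\cJ_\gamma(F,H)=\iint_{t-s\ge1/4}J_\gamma(s,t)^{-\frac1{n+1}}F(s)H(t)\dd s\dd t\,.
$$

\begin{lemma}\label{lem:hls}
With constants depending only on $n$, we have $\cJ_\gamma(F,H)\lesssim\|F\|_p\|H\|_p$. If $\gamma$ is closed with $h_\gamma>0$, $m=\lceil1/h_\gamma\rceil$ and $I_j=[jm\ell_\gamma,(j+1)m\ell_\gamma)$, then
$$
\cJ_\gamma(F,H)\lesssim\sum_{j\in\mathbb Z}\big(\|F\|_{L^p(I_j)}^2+\|H\|_{L^p(I_j)}^2\big)\,.
$$
\end{lemma}

\begin{proof}
Let $\sigma$ be a primitive of $(\det U)^{-2/d}$. Minkowski's determinant inequality gives $\det(\tau(t)-\tau(s))^{1/d}\ge\sigma(t)-\sigma(s)$. So \eqref{eq:Y} implies
$$
J_\gamma(s,t)^{-\frac1{n+1}}\le\frac{\sigma'(s)^{1/q}\sigma'(t)^{1/q}}{(\sigma(t)-\sigma(s))^{2/q}}\,.
$$
The first assertion is now the Hardy--Littlewood--Sobolev inequality in the variable $\sigma$, applied to $F/(\sigma')^{1/p}$ and $H/(\sigma')^{1/p}$.

In the second assertion, \eqref{eq:h} allows us to take $\sigma(t)=-\int_t^\infty\sigma'$. Then $\sigma(t+m\ell_\gamma)=\e^{-\kappa}\sigma(t)$ with $\kappa=2mh_\gamma/d\ge2/d$. For $s\in I_j$ and $t\in I_k$ with $k\le j+1$ we use the first assertion. If $k\ge j+2$, then $\sigma(t)-\sigma(s)\gtrsim|\sigma(s)|$. By H\"older's inequality, the contribution of $I_j\times I_k$ is at most a constant times $\|F\|_{L^p(I_j)}\|H\|_{L^p(I_k)}$ times
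$$
\Big(\int_{I_j}\frac{\sigma'}{\sigma^2}\dd s\int_{I_k}\sigma'\dd t\Big)^{1/q}\le\e^{-\kappa(k-j-1)/q}\,.
$$
Summation over $j$ and $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
By \eqref{eq:par} it suffices to bound $\int_Mf\,G_ag$ for admissible $a$ and $\|f\|_p=\|g\|_p=1$.

\emph{Step 1. Decomposition into long tubes.} Let $(\zeta_\nu)$ be a maximal $\theta$-separated subset of $SM$ and $(\chi_\nu)$ a tame partition of unity subordinate to the balls $B(\zeta_\nu,2\theta)$. The closed balls $Q_\nu$ of radius $5\theta$ around the $\zeta_\nu$ have bounded overlap. Let $\psi\ge0$ be smooth and supported in $[-1,1]$ with $\sum_j\psi(\cdot-j)=1$, and let $N=\lceil T/\theta\rceil$. For $1\le k\le N$ and $l\in\mathbb Z$ we put
$$
a_{\nu kl}(\zeta,r)=a(\zeta,r)\,\chi_\nu(\Phi_{-k\theta}\zeta)\,\psi(r/\theta-l+k)\,.
$$
For each fixed $k$ these amplitudes add up to $a$, and therefore
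$$
a=\frac1N\sum_{\nu,k,l}a_{\nu kl}\,.
$$
They are admissible, and they vanish unless $1/2-\theta\le(l-k)\theta\le T+\theta$; in particular $l\le3N$. On their supports, $\zeta\in\Phi_{k\theta}B(\zeta_\nu,2\theta)$ and $\Phi_r\zeta\in\Phi_{l\theta}B(\zeta_\nu,3\theta)$.

Lemma \ref{lem:dir}, applied to the functions $G_{a_{\nu kl}}g$, yields a vector field $w$. Since $\e^{CT}\theta^{3/2}\le\theta$, the set which that lemma associates with $a_{\nu kl}$ is contained in
$$
E_{\nu k}=\{x:\ w(x)\in\Phi_{k\theta}Q_\nu\ \text{ or }-w(x)\in\Phi_{k\theta}Q_\nu\}\,.
$$
We may thus replace $f$ by $f\id_{E_{\nu k}}$ in $\int f\,G_{a_{\nu kl}}g$, with a total error of at most $\lambda^{2/q}$. Next we apply Lemma \ref{lem:dir} to the functions $G_{\check a_{\nu kl}}(f\id_{E_{\nu k}})$. It yields a second vector field, and sets $E'_{\nu l}$ defined from it in the same way, such that $g$ may be replaced by $g\id_{E'_{\nu l}}$.

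For $s\in[k\theta,(k+1)\theta)$ with $1\le k\le3N$ we set
$$
F_\nu(s)=\theta^{-1/p}\|f\id_{E_{\nu k}}\|_p\,,\qquad H_\nu(s)=\theta^{-1/p}\|g\id_{E'_{\nu k}}\|_p\,,
$$
and we let both functions vanish elsewhere. They are supported in $[0,4T]$. We apply Lemma \ref{lem:piece} with $\zeta_0=\Phi_{k\theta}\zeta_\nu$ and $r_0=(l-k)\theta$. Since $J_{\zeta_\nu}$ changes by at most a factor $2$ on squares of side $\theta$, and since $2/q+2/p=2$, we obtain
\begin{equation}\label{eq:transfer}
\Big|\int_Mf\,G_ag\Big|\lesssim\lambda^{2/q}\Big(1+\frac1N\sum_\nu\cJ_{\gamma_\nu}(F_\nu,H_\nu)\Big)\,,\qquad\gamma_\nu=\gamma_{\zeta_\nu}\,.
\end{equation}

\emph{Step 2. Counting overlaps.} Let $\rho_\nu=F_\nu^p+H_\nu^p$. For fixed $k$ the sets $\Phi_{k\theta}Q_\nu$ have bounded overlap, so
\begin{equation}\label{eq:mass}
\frac1N\sum_\nu\int\rho_\nu\dd s\lesssim1\,.
\end{equation}
Let $\ell_\nu$ be the smallest $t\in[1,4T]$ with $\Phi_tQ_\nu\cap Q_\nu\ne\emptyset$, and let $\ell_\nu=\infty$ if there is none. The intersection is empty for $10\theta<t<1$, by our assumption on the injectivity radius. So if a vector lies in both $\Phi_{k\theta}Q_\nu$ and $\Phi_{k'\theta}Q_\nu$, then $|k-k'|\le10$ or $|k-k'|\theta\ge\ell_\nu$. It follows that, for every interval $I$,
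\begin{equation}\label{eq:mult}
\int_I\rho_\nu\dd s\lesssim1+\frac{\min\{|I|,T\}}{\ell_\nu}\,.
\end{equation}
We will combine this with the inequality
\begin{equation}\label{eq:power}
\|F_\nu\|_{L^p(I)}^2+\|H_\nu\|_{L^p(I)}^2\le\Big(\int_I\rho_\nu\dd s\Big)^{\frac2{n+1}}\int_I\rho_\nu\dd s\,.
\end{equation}

\emph{Step 3. Conclusion.} Suppose that $(T,\theta)$ is closing. In view of \eqref{eq:transfer} and \eqref{eq:mass} it suffices to show that
\begin{equation}\label{eq:goal}
\cJ_{\gamma_\nu}(F_\nu,H_\nu)\lesssim D(1/T)^{\frac2{n+1}}\int\rho_\nu\dd s\,.
\end{equation}
The first part of Lemma \ref{lem:hls}, together with \eqref{eq:mult} and \eqref{eq:power}, gives this with $1+T/\ell_\nu$ in place of $D(1/T)$. This settles the case $\ell_\nu=\infty$.

Otherwise $\dist(\Phi_{\ell_\nu}\zeta_\nu,\zeta_\nu)\le\e^{CT}\theta\le\theta^{1/2}$, and the closing property provides a closed geodesic $\gamma$ with $\ell_\gamma\le3\ell_\nu$. If $h_\gamma\le1/T$, then $T/\ell_\nu\lesssim T/\ell_\gamma\lesssim D(1/T)$, and we are done. If $h_\gamma>1/T$, then \eqref{eq:closing} allows us to replace $\gamma_\nu$ by $\gamma$ in \eqref{eq:goal}, and we use the second part of Lemma \ref{lem:hls}. For the intervals in that lemma, \eqref{eq:mult} gives
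$$
\int_{I_j}\rho_\nu\dd s\lesssim1+\min\{1/h_\gamma,\,T/\ell_\gamma\}\lesssim D(1/T)\,.
$$
So \eqref{eq:goal} follows from \eqref{eq:power}.

Finally, under \eqref{eq:growth} the kernel of $\cJ_{\gamma_\nu}$ is $O((1+t-s)^{-1-\epsilon/(n+1)})$. We decompose $\R$ into unit intervals, on each of which \eqref{eq:mult} is bounded. Then H\"older's inequality and \eqref{eq:power} give $\cJ_{\gamma_\nu}(F_\nu,H_\nu)\lesssim\int\rho_\nu\dd s$.
\end{proof}

\section{Resolvent estimates}

Besides Proposition \ref{prop:long} we use the estimate \eqref{eq:krs} in parabolic regions \cite{FS,BDK} and Sogge's bound $\|\id_{[j,j+1]}(P)\|_{p\to2}^2\lesssim(1+j)^{2/q}$ \cite{So}. For a function $m$ supported in an interval $I$ one has
\begin{equation}\label{eq:window}
\|m(P)\|_{p\to q}\le\|m\|_\infty\|\id_I(P)\|_{p\to2}^2\,.
\end{equation}
Summing over unit intervals and using $2/q<1$, we find for $\lambda\ge1$ that
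\begin{equation}\label{eq:local}
\|m(P)\|_{p\to q}\lesssim\lambda^{2/q}\qquad\text{if}\quad|m(\xi)|\lesssim(1+|\xi-\lambda|)^{-2}\ \text{ for }\xi\ge0\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $\sqrt z=\lambda+\ii\mu$. By complex conjugation we may assume that $\lambda\ge0$. By the estimate in parabolic regions we may assume that $\mu<1$ and that $\lambda$ is large.

\emph{Step 1. Choice of parameters.} For a) we choose a decreasing sequence $\theta_T\le\e^{-AT}$, $T=1,2,\dots$, such that $(T,\theta_T)$ is closing. We let $1/\delta(r)$ be the largest $T$ with $r\ge(\theta_T^{-A}+2)^2$, and $\delta(r)=1$ if there is none. Given $z$ with $\mu\ge\delta(|z|)$, we take $T=\lceil1/\mu\rceil$ and $\theta=\theta_T$. For b) and c) we take $T=\min\{1/\mu,A^{-2}\log(\lambda-1)\}$ and $\theta=\e^{-AT}$; in case b) this pair is closing by the appendix.

In all cases $1\lesssim\mu T\le2$, and \eqref{eq:param} holds for every $\lambda'$ with $|\lambda'-\lambda|\le1$. For such $\lambda'$, and for $b$ as in Proposition \ref{prop:long}, we therefore have
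\begin{equation}\label{eq:K}
\|W_{\lambda'}[b]\|_{p\to q}\lesssim\mathcal K\lambda^{2/q}\,,
\end{equation}
where $\mathcal K=D(\mu)^{2/(n+1)}$ in cases a) and b), and $\mathcal K=1$ in case c).

\emph{Step 2. Narrow spectral windows.} Let $\eta$ be smooth, even, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $\varphi\ge0$ be an even Schwartz function with $\varphi\ge1$ on $[-1,1]$ and with $\hat\varphi$ supported in $[-1,1]$. Then
$$
T\varphi(T(P-\lambda'))+T\varphi(T(P+\lambda'))=\tfrac2\pi\re W_{\lambda'}[\hat\varphi(\cdot/T)]\,,
$$
where $\re$ denotes the self-adjoint part. We split $\hat\varphi(t/T)$ by means of $\eta(t)$ and $1-\eta(t)$. The first piece is smooth and even, so its contribution is covered by \eqref{eq:local}. The second piece is covered by \eqref{eq:K}. Since $\varphi\ge0$, we obtain
\begin{equation}\label{eq:narrow}
T\,\|\id_{[\lambda'-1/T,\lambda'+1/T]}(P)\|_{p\to2}^2\lesssim\mathcal K\lambda^{2/q}\qquad\text{for }|\lambda'-\lambda|\le1\,.
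\end{equation}

\emph{Step 3. Comparison with the parabolic region.} By the functional calculus,
$$
(\lambda+\ii\mu)R\big((\lambda+\ii\mu)^2\big)-(\lambda+\ii)R\big((\lambda+\ii)^2\big)=\ii W_\lambda[b]\,,\qquad b(t)=\e^{-\mu t}-\e^{-t}\,.
$$
The second term on the left has norm $O(\lambda^{2/q})$. We write $b=b_0+b_1+b_2$ with
$$
b_0=\eta b\,,\qquad b_1=(\eta(\cdot/T)-\eta)b\,,\qquad b_2=(1-\eta(\cdot/T))b\,.
$$
Since $b_0(0)=0$, two integrations by parts show that \eqref{eq:local} applies to $W_\lambda[b_0]$. To $W_\lambda[b_1]$ we apply \eqref{eq:K}.

Since $\mu T\approx1$, the $L^1(0,\infty)$ norms of $b_2$ and $b_2''$ are $O(T)$ and $O(1/T)$, respectively. So $W_\lambda[b_2]=m(P)$ with $|m(\xi)|\lesssim T(1+T|\xi-\lambda|)^{-2}$. The part of $m$ where $|\xi-\lambda|\ge1$ is covered by \eqref{eq:local}. We cut the remaining part into windows of length $1/T$. By \eqref{eq:window} and \eqref{eq:narrow} its norm is at most a constant times $\sum_j(1+|j|)^{-2}\mathcal K\lambda^{2/q}$.

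Altogether $\|R(z)\|_{p\to q}\lesssim\mathcal K\lambda^{2/q-1}\approx\mathcal K|z|^{-1/(n+1)}$, as claimed.
\end{proof}

\begin{remark}\label{rem:growth}
By \eqref{eq:Y} and the boundedness of $V$ we have $J_\zeta(0,r)\gtrsim\det U(r)=\exp\int_0^r\tr V$ for $r\ge1$. If the geodesic flow is Anosov, then there are no conjugate points \cite{Kl} and the graph of $V$ is the unstable subspace \cite{Eb}. Thus $\det U$ grows exponentially and \eqref{eq:growth} holds.

The same is true if the sectional curvature is nonpositive and $\tr K=\mathrm{Ric}(\dot\gamma,\dot\gamma)$ does not vanish identically along any geodesic. Indeed, compactness gives $-\int_0^r\tr K\ge cr-C$. The Riccati equation then gives the same kind of bound for $\int_0^r\tr V^2$, and $\tr V^2\lesssim\tr V$ because $V\ge0$.
\end{remark}

\section{Optimality}

The lower bounds come from a Schr\"odinger equation along a geodesic $\gamma$. With $K(t)$ as before, let
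$$
L=2\ii\partial_t+\Delta_y-\langle K(t)y,y\rangle\qquad\text{on }\R\times\R^d\,.
$$
The functions $v(t,y)$ below are smooth, and Schwartz in $y$ locally uniformly in $t$. In the following lemma $M$ may have conjugate points.

\begin{lemma}\label{lem:beam}
For $\mu>0$ the inequality
\begin{equation}\label{eq:beam}
2\mu\|v\|_q^2\le\cN(\mu)\,\|(L+2\ii\mu)v\|_2^2
\end{equation}
holds in each of the following cases.
\begin{enumerate}[a)]
\item The geodesic is closed and primitive, of length $\ell$ and with holonomy $O$, and $v(t+\ell,y)=\e^{\ii\omega}v(t,Oy)$ for some $\omega\in\R$. The norms are taken over $[0,\ell]\times\R^d$.
\item The geodesic is arbitrary and $v$ has compact support in $t$. The norms are taken over $\R\times\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
By approximation we may assume that $v$ has compact support in $y$. We first treat a), and b) for a geodesic which is not closed. In Fermi coordinates $(t,y)$ let
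$$
u=\lambda^{d/4}\e^{\ii\lambda t}v(t,\sqrt\lambda\,y)\,,\qquad z=(\lambda+\ii\mu)^2\,.
$$
In case a) we let $\lambda\to\infty$ along a sequence with $\e^{\ii(\lambda\ell+\omega)}=1$, so that $u$ is a function on the normal bundle of the closed geodesic. We have $g^{tt}=1+\langle Ky,y\rangle+O(|y|^3)$. The other entries of the inverse metric are Euclidean up to $O(|y|^2)$, and the first order coefficients of $\Delta$ are $O(|y|)$. Hence
$$
(\Delta+z)u=\lambda^{1+d/4}\e^{\ii\lambda t}\Big(\big((L+2\ii\mu)v\big)(t,\sqrt\lambda\,y)+O(\lambda^{-1/2})\Big)\,.
$$
We transplant $u$ to $M$ by summing over preimages. The relevant part of $\gamma$ has finitely many self-intersections, none of them tangential. So different sheets overlap, with bounded multiplicity, only for $t$ in a set of measure $O(\lambda^{-1/2})$. Thus
$$
\lambda^{-1/q}\|u\|_q\to\|v\|_q\,,\qquad\lambda^{-1}\|(\Delta+z)u\|_2\to\|(L+2\ii\mu)v\|_2\,.
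$$
The identity $R(z)-R(z)^*=2\ii(\im z)R(z)R(z)^*$ implies $2\lambda\mu\|R(z)\|_{2\to q}^2\le\|R(z)\|_{p\to q}$. Applying $R(z)$ to $(\Delta+z)u$ and letting $\lambda\to\infty$, we obtain \eqref{eq:beam}.

It remains to prove b) for a closed geodesic, whose primitive period we denote by $\ell$. We apply a) to $v_\omega(t,y)=\sum_k\e^{-\ii k\omega}v(t+k\ell,O^{-k}y)$ and average over $\omega\in[0,2\pi]$. By Parseval's identity the average of $\|(L+2\ii\mu)v_\omega\|_2^2$ is $\|(L+2\ii\mu)v\|_2^2$. Since $q\ge2$, Minkowski's inequality and Parseval's identity show that the average of $\|v_\omega\|_q^2$ is at least
$$
\Big\|\Big(\sum_k|v(t+k\ell,O^{-k}y)|^2\Big)^{1/2}\Big\|_{L^q([0,\ell]\times\R^d)}^2\ge\|v\|_q^2\,.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:opt}]
The function $\cN$ is nonincreasing, and $\cN(1)>0$ by Lemma \ref{lem:beam}.

\emph{Part a).} The upper bound follows from Theorem \ref{th:main}. For the lower bound let $\gamma$ be a primitive closed geodesic of length $\ell$, and let $m=(h_\gamma+\delta\ell)^{-1}$. We have to show that $\cN(\delta)\gtrsim m^{2/(n+1)}$, and we may assume that $m$ is larger than a constant depending only on $n$.

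We use $V,U,\tau$ and $B$ from Section \ref{sec:par}. We claim that
\begin{equation}\label{eq:iso}
B^\top B=I+O(1/m)\,,\qquad\int_0^\ell(\det U)^{-2/d}\dd t\gtrsim\|\tau(\ell)\|\,.
\end{equation}
For $d=1$ this is clear from \eqref{eq:h} and the definition of $\tau$. If there are no focal points, then $0\le V\le\tr V$. By \eqref{eq:h}, all singular values of $U(t)$ then lie in $[1,\e^{h_\gamma}]$ for $0\le t\le\ell$, which again gives \eqref{eq:iso}.

For $0\le t\le\ell$ we look for $v$ in the form
$$
v(t,y)=(\det U)^{-1/2}\e^{\frac\ii2\langle Vy,y\rangle}w(t,U^{-1}y)\,,\qquad\hat w(t,\xi)=\e^{-\frac\ii2\langle\tau(t)\xi,\xi\rangle}k(t,\xi)\,,
$$
where $\hat w$ is the unitary Fourier transform in the second variable. By the Riccati equation, $Lv$ is given by the same formulas with $2\ii\partial_tk$ in place of $k$. Moreover, $\|v(t)\|_2=\|k(t)\|_2$. With $\alpha=m\|\tau(\ell)\|$ we put
$$
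k_0(\xi)=\alpha^{d/4}\e^{-\alpha|\xi|^2/2}\,,\qquad k_1(\xi)=\e^{\frac\ii2\langle\tau(\ell)\xi,\xi\rangle}|\det B|^{-1/2}k_0\big((B^\top)^{-1}\xi\big)\,.
$$
We take $k=k_0+\psi(t/\ell)(k_1-k_0)$, where $\psi$ is a fixed smooth function equal to $0$ near $0$ and to $1$ near $1$. The choice of $k_1$ ensures that $v(\ell,y)=v(0,Oy)$. Since $Lv=0$ near $t=0$ and near $t=\ell$, the function $v$ extends smoothly to a function as in Lemma \ref{lem:beam} a), with $\omega=0$.

By \eqref{eq:iso} and the bound $\|\tau(t)\|\le\alpha/m$, we have
$$
\|k_1-k_0\|_2\lesssim1/m\,,\qquad\|\hat w(t)-k_0\|_1\lesssim\alpha^{-d/4}/m\,.
$$
With $\mu=1/(m\ell)\ge\delta$, the first bound gives $\|(L+2\ii\mu)v\|_2^2\lesssim1/(m^2\ell)$. The second one gives $|w(t,\eta)|\gtrsim\alpha^{-d/4}$ for $|\eta|\le\sqrt\alpha$. Hence, by \eqref{eq:iso},
$$
\|v\|_q^q=\int_0^\ell(\det U)^{-2/d}\|w(t)\|_q^q\dd t\gtrsim\frac1\alpha\int_0^\ell(\det U)^{-2/d}\dd t\gtrsim\frac1m\,.
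$$
Now \eqref{eq:beam} yields $\cN(\delta)\ge\cN(\mu)\gtrsim m^{1-2/q}=m^{2/(n+1)}$.

\emph{Part b).} We may assume that $T=1/\delta$ is large. On a surface a nontrivial Jacobi field changes sign at each of its zeros. So there are a nonempty open set $\mathcal O\subset SM$ and a $t_0$ such that, for each $\zeta\in\mathcal O$, the point $\gamma_\zeta(0)$ has a conjugate point $\gamma_\zeta(t)$ with $0<t\le t_0$. Since Liouville measure is invariant, some orbit spends a time at least $cT$ in $\mathcal O$ during $[0,T-t_0]$. Along the corresponding geodesic, $[0,T]$ contains at least $c'T$ disjoint intervals with conjugate endpoints.

Let $Z$ be a complex solution of $Z''+KZ=0$ with $\im(Z'\overline Z)=1$. Then $(\arg Z)'=|Z|^{-2}$, and $\arg Z$ increases by at least $\pi$ between conjugate points. Thus $\int_0^T|Z|^{-2}\dd t\gtrsim T$. The function $v_0=Z^{-1/2}\exp(\ii Z'y^2/(2Z))$ satisfies
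$$
Lv_0=0\,,\qquad\int|v_0|^2\dd y=\sqrt\pi\,,\qquad\int|v_0|^6\dd y=\sqrt{\pi/3}\,|Z|^{-2}\,.
$$
Let $v=\psi(t/T)v_0$ with a fixed $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. Then $\|v\|_6^2\gtrsim T^{1/3}$ and $\|(L+2\ii\delta)v\|_2^2\lesssim1/T$. Lemma \ref{lem:beam} b) gives $\cN(\delta)\gtrsim T^{1/3}$.
\end{proof}

\section*{Appendix}

Here we prove that on a surface without conjugate points the pair $(T,\theta)$ is closing for all $T\ge1$ and $\theta\le\e^{-AT}$, provided $A$ is large. We keep the conventions of Section \ref{sec:par}. Let $\epsilon=\theta^{1/2}$ and $\ell\in[1,4T]$, and suppose that $\dist(\Phi_\ell\zeta,\zeta)\le\epsilon$.

Lift $\zeta$ to a vector at $x_0\in\tilde M$, and let $\alpha$ be the square of the deck transformation which moves $\zeta$ close to $\Phi_\ell\zeta$. Then $\alpha$ preserves orientation and $\dist(\Phi_{2\ell}\zeta,\alpha\zeta)\le\e^{CT}\epsilon$. In particular $\alpha$ is not the identity. The displacement function $F(x)=r(x,\alpha x)$ is smooth and satisfies
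$$
F(x_0)\le3\ell\,,\qquad|\nabla F(x_0)|\le\e^{CT}\epsilon\,.
$$
Its critical points are the points on the axes of $\alpha$, that is, on the geodesics translated by $\alpha$. They are global minima, since for such a point $x$ and any $y$,
$$
kF(x)=r(x,\alpha^kx)\le kF(y)+2r(x,y)\qquad\text{for all }k\ge1\,.
$$

If the Euler characteristic is nonnegative, then $M$ is flat \cite{Ho}. An axis then gives a closed geodesic with $\ell_\gamma\le3\ell$ and $h_\gamma=0$, and we are done. Otherwise the metric is bi-Lipschitz equivalent to a hyperbolic one. In the hyperbolic metric the distance from $x$ to the axis of $\alpha$ is at most the displacement of $x$ plus a constant, uniformly in $\alpha$. So on the cylinder $\tilde M/\langle\alpha\rangle$ the sets $\{F\le t\}$ are compact and have diameter $O(t)$.

In particular, $F$ attains its minimum $\ell_\gamma\le3\ell$ on an axis $\gamma$ which passes within distance $CT$ of $x_0$. We may assume that $h_\gamma>1/T$, and we will prove \eqref{eq:closing}.

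\emph{Step 1.} We show that
\begin{equation}\label{eq:nearmin}
F(x_0)\le\ell_\gamma+\e^{CT}\epsilon^{1/8}\,.
\end{equation}
Let $\rho=\epsilon^{1/2}$ and let $x(u)$, $|u|\le\rho$, be the geodesic through $x(0)=x_0$ orthogonal to the segment from $x_0$ to $\alpha x_0$. Put $S(u,u')=r(x(u),\alpha x(u'))$ and $f(u)=S(u,u)$. The segments from $x(u)$ to $\alpha x(u')$ cross both transversals almost orthogonally and in the same direction. Since $\alpha$ preserves orientation, $-\partial_1\partial_2S\approx1/J\ge\e^{-CT}$.

A critical point of $f$ lies on an axis. If there is one, then $F(x_0)\le\ell_\gamma+2\rho$, and \eqref{eq:nearmin} holds. Otherwise $f'$ has constant sign. Since $|f'(0)|\le\e^{CT}\rho^2$ and $|f'''|\le\e^{CT}$, Taylor's formula then gives $|f''(0)|\le\e^{CT}\rho$. Consequently $|f-f(0)|\le\e^{CT}\rho^3$ on $[-\rho,\rho]$.

We now use an identity familiar from Aubry--Mather theory (see, e.g., \cite{Ba}),
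$$
S(u,u')=f(u)+\int_u^{u'}\partial_2S(v,v)\dd v-\int_u^{u'}\!\!\int_u^v\partial_1\partial_2S(w,v)\dd w\dd v\,.
$$
Let $k=\lfloor\rho^{-1/4}\rfloor$ and minimize $\sum_{j=0}^{k-1}S(u_j,u_{j+1})$ over $|u_j|\le\rho$ with $u_0=u_k=0$. The single integrals cancel in the sum, so a minimizer satisfies
$$
kf(0)\ge\sum_jS(u_j,u_{j+1})\ge kf(0)-k\e^{CT}\rho^3+\e^{-CT}\sum_j(u_{j+1}-u_j)^2\,.
$$
By the Cauchy--Schwarz inequality, $\max_ju_j^2\le\e^{CT}k^2\rho^3<\rho^2$. The minimizer is therefore an interior critical point, and the broken geodesic through the points $\alpha^jx(u_j)$ has no corners. Since geodesics in $\tilde M$ are minimizing,
$$
k\big(F(x_0)-\e^{CT}\rho^3\big)\le r(x_0,\alpha^kx_0)\le k\ell_\gamma+CT\,.
$$
This proves \eqref{eq:nearmin}.

\emph{Step 2.} By the second variation formula, the second derivative of $F$ normal to the axis at $\gamma(s)$ equals $Z'(s+\ell_\gamma)-Z'(s)$, where $Z$ is the solution of $Z''+KZ=0$ with $Z(s)=Z(s+\ell_\gamma)=1$. The Poincar\'e map has determinant $1$ and trace $2\cosh h_\gamma$, so this quantity is
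$$
\frac{2\cosh h_\gamma-2}{J_\gamma(s,s+\ell_\gamma)}\ge\e^{-CT}\,.
$$
Taylor's formula gives a constant $C_1$ such that
$$
F(x)\ge\ell_\gamma+\e^{-C_1T}r(x,\gamma)^2\qquad\text{if } r(x,\gamma)\le\e^{-C_1T}\,.
$$
On the cylinder, $F$ is proper and has no critical values above $\ell_\gamma$. Hence the sets $\{F\le t\}$ with $t>\ell_\gamma$ are deformation retracts of the cylinder, and so they are connected. For $t=\ell_\gamma+\e^{CT}\epsilon^{1/8}$ and $A$ large, such a set contains $\gamma$ but no point at distance exactly $\e^{-C_1T}$ from $\gamma$. By \eqref{eq:nearmin} it contains $x_0$. It follows that $r(x_0,\gamma)\le\e^{-C_1T}$, and then that $r(x_0,\gamma)\le\e^{CT}\epsilon^{1/16}$.

The direction from $x$ to $\alpha x$ is an $\e^{CT}$-Lipschitz function of $x$ near $x_0$. It is tangent to $\gamma$ on the axis, and at $x_0$ it is within $\e^{CT}\epsilon$ of $\zeta$. Therefore $\dist(\zeta,\dot\gamma(0))\le\e^{CT}\theta^{1/32}$ for a suitable parametrization of $\gamma$. For large $A$ this implies \eqref{eq:closing}.

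\begin{thebibliography}{99}

\bibitem{Ba} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported \textbf{1} (1988), 1--56.

\bibitem{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276.

\bibitem{BHSS} M. D. Blair, X. Huang, Y. Sire, C. D. Sogge, \emph{Uniform Sobolev estimates on compact manifolds involving singular potentials}, Rev. Mat. Iberoam. \textbf{38} (2022), 1239--1286.

\bibitem{BS} M. D. Blair, C. D. Sogge, \emph{Logarithmic improvements in $L^p$ bounds for eigenfunctions at the critical exponent in the presence of nonpositive curvature}, Invent. Math. \textbf{217} (2019), 703--748.

\bibitem{Bo} Y. Bonthonneau, \emph{The $\Theta$ function and the Weyl law on manifolds without conjugate points}, Doc. Math. \textbf{22} (2017), 1275--1283.

\bibitem{BSSY} J. Bourgain, P. Shao, C. D. Sogge, X. Yao, \emph{On $L^p$-resolvent estimates and the density of eigenvalues for compact Riemannian manifolds}, Comm. Math. Phys. \textbf{333} (2015), 1483--1527.

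\bibitem{BDK} N. Burq, D. Dos Santos Ferreira, K. Krupchyk, \emph{From semiclassical Strichartz estimates to uniform $L^p$ resolvent estimates on compact manifolds}, Int. Math. Res. Not. (2018), 5178--5218.

\bibitem{Ca} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. USA \textbf{59} (1968), 349--353.

\bibitem{CV} A. P. Calder\'on, R. Vaillancourt, \emph{A class of bounded pseudo-differential operators}, Proc. Nat. Acad. Sci. USA \textbf{69} (1972), 1185--1187.

\bibitem{Cu} J.-C. Cuenin, \emph{From spectral cluster to uniform resolvent estimates on compact manifolds}, arXiv:2011.07254.

\bibitem{DKS} D. Dos Santos Ferreira, C. E. Kenig, M. Salo, \emph{On $L^p$ resolvent estimates for Laplace--Beltrami operators on compact manifolds}, Forum Math. \textbf{26} (2014), 815--849.

\bibitem{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. \textbf{8} (1973), 437--463.

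\bibitem{FS} R. L. Frank, L. Schimmer, \emph{Endpoint resolvent estimates for compact Riemannian manifolds}, J. Funct. Anal. \textbf{272} (2017), 3904--3918.

\bibitem{Gr} L. W. Green, \emph{A theorem of E. Hopf}, Michigan Math. J. \textbf{5} (1958), 31--34.

\bibitem{Ho} E. Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. USA \textbf{34} (1948), 47--51.

\bibitem{Hor} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{HS} X. Huang, C. D. Sogge, \emph{Curvature and sharp growth rates of log-quasimodes on compact manifolds}, Invent. Math. \textbf{239} (2025), 947--1008.

\bibitem{Ke} B. Keeler, \emph{A logarithmic improvement in the two-point Weyl law for manifolds without conjugate points}, Ann. Inst. Fourier; arXiv:1905.05136.

\bibitem{KRS} C. E. Kenig, A. Ruiz, C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. \textbf{55} (1987), 329--347.

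\bibitem{Kl} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. \textbf{99} (1974), 1--13.

\bibitem{Le} S. Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. \textbf{241} (2006), 56--98.

\bibitem{Ra} J. V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. \textbf{51} (1976), 219--242.

\bibitem{So} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. \textbf{77} (1988), 123--138.

\bibitem{St} E. M. Stein, \emph{Oscillatory integrals in Fourier analysis}, Beijing lectures in harmonic analysis, Ann. of Math. Stud. 112, Princeton Univ. Press, 1986, 307--355.

\bibitem{Zh} C. Zhang, \emph{Sharp logarithmic improvements for spectral projections}, arXiv:2612.01971.

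\end{thebibliography}

\end{document}
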